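\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\SS{\mathcal{S}}
\def\mm{\mathfrak{m}}
\def\ee{\mathbf{e}}
\def\eps{\varepsilon}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
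\numberwithin{equation}{section}

\title{Slopes of Hilbert modular forms over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Birkbeck's conjecture on the slopes of $U_p$ acting on overconvergent Hilbert modular forms for every real quadratic field, every unramified prime $p>100$ and every sufficiently small tame level, once the conductor of the nebentypus is large. The slopes are obtained by a simple recipe from classical slopes in parallel weight $2$. We also prove that all of them scale exactly as the weight approaches the boundary of weight space.
\end{abstract}

\maketitle

\section{Introduction}

The slopes of a space of overconvergent modular forms are the $p$-adic valuations of the non-zero eigenvalues of the compact operator $U_p$. They vary with the weight in a complicated way in the centre of weight space. They become much more regular near its boundary, which is where one finds the classical weights with highly ramified nebentypus.

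Over $\QQ$, this regularity was first established by Buzzard--Kilford \cite{BK} for $p=2$ and tame level $1$. After work of Wan--Xiao--Zhang \cite{WXZ}, it was proved for definite quaternion algebras by Liu--Wan--Xiao \cite{LWX}: close enough to the boundary, the slopes are the valuation of the weight parameter times a fixed finite union of arithmetic progressions. Their proof rests on the fact that the Newton polygon of $U_p$ touches its Hodge polygon at regular intervals, which cuts the problem into pieces of bounded size.

For Hilbert modular forms over a field of degree $g$, Birkbeck \cite[Conjecture 1 and Section 4.7]{Bi2} predicted a different shape. Near the boundary, the slopes should be a union, over $(a_1,\dots,a_g)\in\ZZ_{\ge0}^g$, of finite multisets shifted by $a_1+\dots+a_g$. These multisets should be periodic in the $a_i$, should be given by classical slopes in the smallest weight, and should depend on the algebraic part of the weight only through its component. In \cite{Bi3} he proved a version of this for $\QQ(\sqrt5)$, the inert prime $2$ and level $U_0(4)$. He also gave numerical evidence that the slopes scale as the conductor grows.

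When $p$ is totally split, $U_p$ is a product of partial operators which can be treated one at a time. This was used by Johansson--Newton \cite{JN} and by Ren--Zhao \cite{RZ}, who decompose the eigenvariety over the boundary into finite pieces and confine the slopes of each piece to an interval. Exact scaling of the slopes is left as a conjecture in \cite[Section 1.3]{RZ}. When $p$ is inert there are no partial operators, and the Newton and Hodge polygons appear not to touch \cite{Bi3}. The same difficulty occurs for unitary groups, where the upper and lower bounds of Ye \cite{Ye} do not meet.

We prove the recipe and the scaling for real quadratic fields, at inert and split primes alike. The notation is explained in Section \ref{sec:back}. In particular $[n_1,n_2]$ is the weight usually called $(n_1+2,n_2+2)$, and $\SS^\dagger$ and $\SS$ denote the multisets of overconvergent and classical slopes.

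\begin{thm*}
Let $F$ be a real quadratic field, let $p>100$ be unramified in $F$, and fix a sufficiently small tame level. There is an $m_0$ such that the following holds for every arithmetic weight $\lambda=[n_1,n_2]\psi$ of conductor $p^m$ with $m\ge m_0$.
\begin{enumerate}
\item There is a multiset $\Sigma_\eps$, depending only on the reduction $\eps$ of $\lambda$, such that
\[\SS^\dagger(\lambda)=\frac{1}{p^{m-2}(p-1)}\,\Sigma_\eps .\]
\item There are explicit weights $\lambda_{a,b}$ of parallel weight $2$ and conductor $p^m$, depending only on $a,b$ modulo $p^2-1$, such that
\[\SS^\dagger(\lambda)=\bigcup_{a,b\ge0}\big(\SS(\lambda_{a,b})+a+b\big).\]
If $n_1,n_2\ge0$, then $\SS(\lambda)$ is the part of this union with $a\le n_1$ and $b\le n_2$.
\end{enumerate}
\end{thm*}

The multiset $\Sigma_\eps$ consists of the slopes at a weight of characteristic $p$, in the sense of \cite{AIP}. The content of (1) is that a single $m_0$ works for all of the infinitely many slopes. We prove it for all weights in a neighbourhood of a boundary annulus of the parallel weight line (Theorem \ref{thm:const}).

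The proof does not need the two polygons to touch. In characteristic $p$ we attach to each slope $s$ a normalized matrix $H_s$ representing $1-XU_p$, and show that its elementary divisors are bounded independently of $s$. There are two steps. First, the distance between the Newton and Hodge polygons at slope $s$, which is the sum of these elementary divisors, is $O(s)$. This uses Serre weights and a transversality statement for $\SL_2(\OO_F/p^2)$. Second, $U_p$ has many approximate symmetries. They turn a single elementary divisor of size $N$ into a contribution of order $s\log N$ at suitable large slopes $s$. Hence $N$ is bounded.

The estimates on Mahler coefficients are adapted from \cite{LWX}. Localizing at a residual representation and using its Serre weights follows the approach to slopes in \cite{LTXZ}. Bounding the number of small singular values by a determinant is an idea familiar from L\"uck \cite{Luc}. The passage from (1) to (2) is the analogue of a theorem of Bergdall--Pollack \cite{BP} over $\QQ$.

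The theorem does not cover small primes (such as the one in \cite{Bi3}) or conductors below $p^{m_0}$. The counting argument is special to quadratic fields; see Remark \ref{rmrk:deg}.

\section{Background}\label{sec:back}

As in \cite{Bi2,Bi3}, we work on a totally definite quaternion algebra $D/F$ split at $p$. If $D$ is split at every finite place, this gives the slopes of cuspidal Hilbert modular forms, by \cite{Bi1}. Throughout, $p>100$ is unramified in $F$ and $\val_p(p)=1$.

\begin{nota}
\begin{itemize}
\item Let $\OO=\OO_F\otimes\ZZ_p$, $\FF=\FF_{p^2}$ and $W=W(\FF)\subset\OO_{\CC_p}$. Let $\tau_1,\tau_2:\OO\to W$ be the two $\ZZ_p$-algebra maps and $\Tr=\tau_1+\tau_2$.
\item Let $I\subset \mathrm{GL}_2(\OO)$ be the group of matrices which are upper triangular modulo $p$. Put
\[n(b)=\smat1b01,\qquad n^-(c)=\smat10c1,\qquad \iota_a=\smat pa01,\qquad \eta_c=\iota_0\,n^-(pc)=\smat p0{pc}1 .\]
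\item Let $K^p$ be the tame level and $E=\OO_F^\times\cap K^p$. We assume it is \emph{sufficiently small}: $x^{-1}D^\times x\cap K^pI=E$ for every finite idele $x\in D_f^\times$. Let $t=\#D^\times\backslash D_f^\times/K^pI$.
\end{itemize}
\end{nota}

Multiplying matrices shows that for $\gamma\in I$ and $a\in\OO$ we have
\begin{equation}\label{eq:move}
\gamma\,\iota_a=\iota_{\gamma(a)}\,\gamma'\quad\text{with }\gamma'\in I .
\end{equation}

\begin{defn}
A \emph{weight} with values in a topological ring $B$ is a pair $\lambda=(\kappa,\nu)$ of continuous characters $\OO^\times\to B^\times$ with $\kappa\nu^2$ trivial on $E$. We set $\nu(p)=1$. The monoid generated by $I$ and $\iota_0$ acts on continuous functions $\OO\to B$ by
\[(f|\gamma)(x)=\nu(\det\gamma)\,\kappa(cx+d)\,f\Big(\frac{ax+b}{cx+d}\Big),\qquad\gamma=\smat abcd .\]
For a right $I/E$-module $V$, let $S(V)$ be the space of $f:D^\times\backslash D_f^\times/K^p\to V$ with $f(xu)=f(x)|u$ for $u\in I$. We define
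\[(U_pf)(x)=\sum_{c\in\OO/p}f(x\eta_c^{-1})|\eta_c .\]
\end{defn}

This is the normalized operator called $U_p^0$ in \cite{Bi3}. Evaluation at double coset representatives gives $S(V)\cong V^t$. By \eqref{eq:move}, $U_p$ is then a $t\times t$ matrix whose entries are sums of operators
\begin{equation}\label{eq:term}
f\longmapsto(f|\iota_a)|\gamma,\qquad a\in\OO,\ \gamma\in I,
\end{equation}
and the pairs $(a,\gamma)$ which occur do not depend on the weight.

For a $\CC_p$-valued weight $\lambda$, overconvergent forms are obtained by taking for $V$ the functions analytic on cosets of $p^r\OO$, for any large $r$. We write $P_\lambda(X)$ for $\det(1-XU_p)$ on this space and $\SS^\dagger(\lambda)$ for its multiset of slopes. The \emph{reduction} of $\lambda$ is the $\FF$-valued weight obtained by reducing modulo the maximal ideal. It depends only on the component of weight space containing $\lambda$, and there are finitely many possibilities for it.

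\begin{defn}
A weight is \emph{arithmetic} if
\[\kappa=\psi\,\tau_1^{n_1}\tau_2^{n_2},\qquad\nu=\psi'\,\tau_1^{v_1}\tau_2^{v_2},\]
where $n_1+2v_1=n_2+2v_2$ are formed from integers $n_i,v_i$, the character $\psi$ has finite order, and $\psi'$ is trivial on $1+p\OO$. We denote it by $[n_1,n_2]\psi$. Its \emph{conductor} is $p^m$, where $m\ge1$ is least such that $\psi$ is trivial on $1+p^m\OO$. If $n_1,n_2\ge0$, classical forms are obtained from the functions which on each coset of $p^{m-1}\OO$ are polynomials of degree at most $n_i$ in $\tau_i(x)$. We write $P^{\rm cl}_\lambda(X)$ and $\SS(\lambda)$ for the corresponding polynomial and slopes.
\end{defn}

These are the usual spaces of level $U_0(p^m)$, written at level $I$; see \cite[Section 11]{Buz}. Let $\rho_i$ be the weight $(\tau_i^{-2},\tau_i)$. The next identity is the numerical form of the BGG resolution.

\begin{prop}\label{prop:bgg}
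Let $\lambda=[n_1,n_2]\psi$ with $n_i\ge0$, and put $a=n_1+1$, $b=n_2+1$. Then
\[P^{\rm cl}_\lambda(X)\,P_{\lambda\rho_1^a}(p^aX)\,P_{\lambda\rho_2^b}(p^bX)=P_\lambda(X)\,P_{\lambda\rho_1^a\rho_2^b}(p^{a+b}X).\]
\end{prop}

\begin{proof}
The trace of $U_p^n$ is a sum of traces of operators $|\delta$, over a list of matrices $\delta$ independent of the weight, with $\det\delta\in p^n\OO^\times$. Each $\delta$ contracts $\OO$ to a fixed point $x_\delta$. Let $(c,d)$ be its bottom row, and put $d_\delta=cx_\delta+d$, $\mu=\det\delta/d_\delta^2$ and $\lambda(\delta)=\nu(\det\delta)\kappa(d_\delta)$.

Only the coset containing $x_\delta$ contributes to the trace. There the operator is triangular on monomials in the $\tau_i(x-x_\delta)$, with diagonal entries $\lambda(\delta)\tau_1(\mu)^{k_1}\tau_2(\mu)^{k_2}$. So the classical trace is the overconvergent trace times $(1-\tau_1(\mu)^a)(1-\tau_2(\mu)^b)$. As $\tau_i(\mu)=p^n\rho_i(\delta)$, the logarithms of the two sides agree.
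\end{proof}

\section{Slopes}

We first construct a matrix for $U_p$ which makes sense in both characteristics.

\begin{nota}
\begin{itemize}
\item Let $B$ be a $W$-algebra which is complete for a non-zero-divisor $T$, with $p\in T^{20}B$. Put $Q=1+T$. Fix an $\FF$-valued weight $\eps=(\bar\kappa,\bar\nu)$. Unless stated otherwise we use the weight $\lambda_{\eps,T}$ given, with Teichm\"uller lifts, by
\[\kappa(z)=[\bar\kappa(z)]\,Q^{\Tr(\log z)/p},\qquad\nu(z)=[\bar\nu(z)].\]
\item Fix a $\ZZ_p$-basis $\omega_1,\omega_2$ of $\OO$, with coordinates $x_1,x_2$. For $j\in\ZZ_{\ge0}^2$ put $|j|=j_1+j_2$ and $e_j(x)=\binom{x_1}{j_1}\binom{x_2}{j_2}$. Put $\Delta_\alpha f(x)=f(x+\omega_\alpha)-f(x)$ for $\alpha=1,2$. The Mahler expansion of a continuous $f:\OO\to B$ is $\sum_j\Delta^jf(0)e_j$.
\item Let $M=\{g:\Delta^kg(0)\in T^{5|k|}B\text{ for all }k\}$. This is a ring, preserved by $\delta_\alpha=T^{-5}\Delta_\alpha$.
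\item Put $\ee_c(x)=Q^{\Tr(cx)}$. Let $\mathcal C$ be the set of $c\in\OO$ for which $c_\alpha:=\Tr(c\omega_\alpha)$ lies in $\{0,\dots,p-1\}$ for $\alpha=1,2$. It is a set of representatives for $\OO/p$.
\item In sums below, $g_r\in\ZZ_p[x_1,x_2]$ has degree at most $r$. A function $G=\sum_{r\ge1}p^{\lceil r/2\rceil}g_r$ is called \emph{small}.
\end{itemize}
\end{nota}

\begin{lem}\label{lem:mahler}
\begin{enumerate}
\item If $Y\in T^{5r+n}B$ with $n\ge1$, then $(1+Y)^{g_r}\in1+T^nM$. If $G$ is small, then $Q^G\in1+T^{10}M$.
\item If $g=\sum_{r\ge1}p^{r-1}g_r$, then the $j$-th Mahler coefficient of $\binom gn$ is divisible by $p^{|j|-n}$. Modulo $p$, the coefficients with $|j|=n$ depend only on the linear part of $g$ modulo $p$.
\item For $\gamma\in I$, the map $g\mapsto g\circ\gamma$ preserves $M$, and
\[g|\gamma=\nu(\det\gamma)\kappa(\gamma_{22})\,\ee_c\,Q^G\cdot(g\circ\gamma)\]
with $c\in\mathcal C$ and $G$ small. Here $c\equiv\gamma_{21}/(p\gamma_{22})\bmod p$.
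\end{enumerate}
\end{lem}

\begin{proof}
For (1), expand $(1+Y)^{g_r}=\sum_lY^l\binom{g_r}l$ and note that $\binom{g_r}{l}$ has degree at most $rl$. For the second statement use
\begin{equation}\label{eq:power}
(1+Y)^{p^e}-1\in Y\cdot(p,Y^{p-1})^e .
\end{equation}
This gives $Q^{p^e}-1\in T^{20e}B$, and $20e\ge5r+10$ for $e=\lceil r/2\rceil$.

For (2), let $Y$ be a variable. Then $(1+Y)^g=\prod_r(1+Y_r)^{g_r}$ with $Y_r=(1+Y)^{p^{r-1}}-1\in(p,Y)^r$. So its $j$-th Mahler coefficient lies in $(p,Y)^{|j|}$, and we take the coefficient of $Y^n$. Modulo $p$ we have $Y_r=Y^{p^{r-1}}$. Hence the factors with $r\ge2$, the constant term and the linear terms divisible by $p$ do not contribute to $Y^{|j|}e_j$.

For (3), we have
\begin{equation}\label{eq:gamma}
\gamma(x)=\gamma(0)+ux+\sum_{r\ge2}p^{r-1}u_rx^r,\qquad u\in\OO^\times,\ u_r\in\OO,
\end{equation}
so (2) applies to both coordinates of $\gamma(x)$. Also $\Tr\log(1+pc'x)/p-\Tr(cx)$ is small if $c'\equiv c\bmod p$.
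\end{proof}

We always write an index $j$ as $i+pk$ with $i\in\{0,\dots,p-1\}^2$, and call $|k|$ its \emph{level}. Put
\[Z_\alpha=\prod_{c=0}^{p-1}(1+\Delta_\alpha-Q^c),\qquad\partial_j=\Delta^iZ^k,\qquad h(j)=|i|+(p-1)|k|=|j|-|k| .\]
Since $\partial_j\equiv\Delta^j\bmod T$, the numbers $\partial_jf(0)$ identify continuous functions with null sequences in $B$.

\begin{defn}
Let $L$ be the set of $f$ for which all $T^{-5|k|}\partial_jf(0)$ lie in $B$. Let $L^+\subset L$ be the set of $f$ for which all $T^{-5|k|-h(j)}\partial_jf(0)$ lie in $B$. We call these numbers the \emph{coordinates} of $f$ in $L$ and in $L^+$. They identify each module with a product of copies of $B$.
\end{defn}

The operators $z_\alpha=T^{-5}Z_\alpha$ on $L$ and $z_\alpha^+=T^{-p-4}Z_\alpha$ on $L^+$ have the same matrix, namely the shift of the index $k_\alpha$.

\begin{lem}\label{lem:lattices}
\begin{enumerate}
\item We have $f\in L$ if and only if $f|\iota_b\in M$ for all $b\in\OO$. In this case
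\[z^kf(b)\equiv\delta^k(f|\iota_b)(0)\bmod T^4 .\]
\item We have $L^+=\bigoplus_{c\in\mathcal C}\ee_cM$. There is $\beta\in -1+TB$ such that for $g\in M$ the $j$-th coordinate of $\ee_cg$ in $L^+$ is congruent modulo $T^4$ to
\[\beta^{|k|}\,y(c)^i\,\delta^kg(0),\qquad\text{where }y_\alpha(c)=(Q^{c_\alpha}-1)/T .\]
\item Both $L$ and $L^+$ are stable under $I$, and $U_pS(L)\subset S(L^+)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $Z'_\alpha=(1+\Delta_\alpha)^p-1$. Then $f\in L$ means that $Z^kf$ is divisible by $T^{5|k|}$ for every $k$. The condition on the $f|\iota_b$ is the same statement for $Z'$. Now $Z_\alpha\equiv Z'_\alpha$ modulo $1+Q+\dots+Q^{p-1}$, which lies in $(p,T^{p-1})\subset T^{20}B$. Both claims follow by binomial expansion.

(2) We have $(1+\Delta_\alpha)(\ee_cg)=\ee_c\,Q^{c_\alpha}(1+\Delta_\alpha)g$. Using $Q^p\equiv1\bmod T^{20}$, we get
\begin{equation}\label{eq:zplus}
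z_\alpha^+(\ee_cg)=\ee_c\,\delta_\alpha\big(\beta+T^4R(\delta_\alpha)\big)g,\qquad\beta=\prod_{d=1}^{p-1}\frac{1-Q^d}{T},
\end{equation}
for a polynomial $R$ over $B$ depending on $c_\alpha$. Similarly $T^{-1}\Delta_\alpha(\ee_cg)=\ee_c(y_\alpha(c)+T^4Q^{c_\alpha}\delta_\alpha)g$. This proves the formula. As $y_\alpha(c)\equiv c_\alpha\bmod T$, the map $\bigoplus_cM\to L^+$ is an isomorphism modulo $T$ by Vandermonde's determinant, hence an isomorphism.

(3) For $L$, use (1), \eqref{eq:move} and Lemma \ref{lem:mahler}(3), noting that $p^2$ divides $\gamma'_{21}$. For $L^+$, note that by \eqref{eq:gamma} the function $\ee_c\circ\gamma$ is a constant times $\ee_{c'}Q^G$, with $c'\in\mathcal C$ and $G$ small. The last claim follows from \eqref{eq:term}.
\end{proof}

Let $A_\lambda$ be the matrix of $U_p:S(L)\to S(L^+)$ in weight $\lambda$, acting on columns of coordinates. Its indices are $t$ copies of each $j$, and sums over $j$ below include these copies. Each row tends to zero, because the basis vectors of $L$ of level $\ell$ are divisible by $T^{5\ell}$ as functions. The matrix of $U_p$ on $S(L)$ is $\diag(T^{h(j)})A_\lambda$. We write $A$ for the matrix obtained from $B=\FF[[T]]$ and $\lambda=\lambda_{\eps,T}$.

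\begin{prop}\label{prop:cong}
Let $N_0\ge1$ and $N=N_0+20$. Let $B=\OO_{\CC_p}$ and $0<\val_p(T)\le1/N$. Suppose that $\lambda$ is a weight with $\lambda\equiv\lambda_{\eps,T}\bmod T^N$. Then $U_pS(L)\subset S(L^+)$ in weight $\lambda$, and
\[P_\lambda(X)=\det\big(1-X\diag(T^{h(j)})A_\lambda\big).\]
Moreover, $A_\lambda\bmod T^{N_0}$ is the image of $A$ under $\FF[T]/T^{N_0}\to\OO_{\CC_p}/T^{N_0}$.
\end{prop}

\begin{proof}
The matrix in weight $\lambda_{\eps,T}$ is defined over $W[[T,u]]/(p-uT^{20})$ and commutes with change of ring. Setting $u=0$ gives $A$. Setting $u=p/T^{20}\in T^{N_0}\OO_{\CC_p}$ gives the congruence for $\lambda_{\eps,T}$.

Passing to $\lambda$ multiplies \eqref{eq:term} by a constant in $1+T^NB$ and by a function $\xi(1+pcx)$, where $\xi$ is a character congruent to $1$ modulo $T^N$. Expanding the logarithm writes this function as a product of factors $(1+Y)^{p^eg_r}$ with $Y\in T^NB$ and $r\le2e+1$. By \eqref{eq:power} and Lemma \ref{lem:mahler}(1), it lies in $1+T^{N_0}M$. Since $L^+$ is an $M$-module, the first and last claims follow.

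By Amice's theorem and Lemma \ref{lem:lattices}(1), $L[1/p]$ embeds continuously in the space $V$ of functions analytic on cosets of $p^r\OO$, for $r$ large. Each term of $U_p^{r+1}$ has the form $f\mapsto f(a+p^{r+1}x)|\gamma$ with $\gamma\in I$. For $f\in V$, the function $f(a+p^{r+1}x)$ is a bounded power series in $px_1,px_2$, so it lies in $M[1/p]$. Hence $U_p^{r+1}$ maps $S(V)$ into $S(L)[1/p]$. The two compact operators therefore have the same generalized eigenspaces for non-zero eigenvalues, and so the same determinant \cite{Ser}.
\end{proof}

\begin{nota}
Let $v$ be the valuation with $v(T)=1$. Write $\det(1-X\diag(T^{h(j)})A)=\sum_nc_nX^n$, and let $\Sigma_\eps$ be its multiset of slopes. For rational $s\ge0$, with $x^+=\max(x,0)$, put
\[H_s=\diag\big(T^{(s-h(j))^+}\big)-X\diag\big(T^{(h(j)-s)^+}\big)A,\qquad
\gap(s)=\min_n\big(v(c_n)-ns\big)+\sum_j(s-h(j))^+ .\]
Let $e$ be the denominator of $s$. We view $H_s$ as a matrix over the valuation ring of $\FF((T^{1/e}))(X)$ for the Gauss valuation, in which $v(X)=0$. Let $H_s(n)$ be its truncation to the indices with $h(j)<n$. By \emph{elementary divisors} we mean the valuations of the diagonal entries of the Smith form.
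\end{nota}

Since $H_s=\diag(T^{(s-h(j))^+})\big(1-XT^{-s}\diag(T^{h(j)})A\big)$, we have
\begin{equation}\label{eq:gap}
v(\det H_s(n))=\gap(s)\qquad\text{for all large }n.
\end{equation}

The main theorem will follow from the next lemma, whose proof occupies Sections \ref{sec:key} and \ref{sec:gap}.

\begin{lem}\label{lem:key}
There is an integer $N_0$ such that, for every rational $s\ge0$ and every $n\ge s+N_0$, all elementary divisors of $H_s(n)$ are less than $N_0$.
\end{lem}

\begin{thm}\label{thm:const}
There is an $N$ with the following property. If $T\in\CC_p$ satisfies $0<\val_p(T)\le1/N$ and $\lambda$ is a weight with $\lambda\equiv\lambda_{\eps,T}\bmod T^N$, then
\[\SS^\dagger(\lambda)=\val_p(T)\cdot\Sigma_\eps .\]
\end{thm}

\begin{proof}
Choose $N_0$ which works for all $\eps$, and put $N=N_0+20$. Normalize $v$ on $\CC_p$ by $v(T)=1$. For a given $s$, choose a root $T^{1/e}\in\CC_p$ and define $H_{s,\lambda}$ from $A_\lambda$ as above.

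The map $\FF[T^{1/e}]/T^{N_0}\to\OO_{\CC_p}/T^{N_0}$ sends primitive polynomials in $X$ to primitive polynomials. It therefore extends to the Gauss valuation rings modulo $T^{N_0}$. By Proposition \ref{prop:cong} it sends $H_s(n)$ to $H_{s,\lambda}(n)$, and it sends a Smith form to a Smith form. By Lemma \ref{lem:key}, the two matrices have the same elementary divisors for large $n$.

By \eqref{eq:gap} and its analogue for $\lambda$, the number $\min_n(v(c_n)-ns)$ is unchanged when the $c_n$ are replaced by the coefficients of $P_\lambda$. This holds for every rational $s\ge0$, so the Newton polygons agree.
\end{proof}

\begin{defn}
Let $\lambda=[n_1,n_2]\psi$ and $a,b\in\ZZ$. Let $\lambda_{a,b}$ be the finite order weight which agrees with $(\psi,1)$ on $1+p\OO$ and has the same reduction as $\lambda\rho_1^a\rho_2^b$.
\end{defn}

The $p$-primary part of $\psi$ is trivial on $E$, since units have norm $\pm1$. So $\lambda_{a,b}$ is indeed a weight. It is arithmetic with $n_1=n_2=0$, that is, of parallel weight $2$. It depends only on $a,b$ modulo $p^2-1$.

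\begin{thm}\label{thm:main}
There is an $m_0$ such that every arithmetic weight $\lambda=[n_1,n_2]\chi$ with $\chi=\psi$ of conductor $p^m$, $m\ge m_0$, and with reduction $\eps$, satisfies
\[\SS^\dagger(\lambda)=\frac1{p^{m-2}(p-1)}\,\Sigma_\eps=\bigcup_{a,b\ge0}\big(\SS(\lambda_{a,b})+a+b\big).\]
If $n_1,n_2\ge0$, then
\[\SS(\lambda)=\bigcup_{a=0}^{n_1}\bigcup_{b=0}^{n_2}\big(\SS(\lambda_{a,b})+a+b\big).\]
\end{thm}

\begin{proof}
The group $1+p\OO$ is the product of $1+p\ZZ_p$ and its norm one subgroup, which is isomorphic to $\ZZ_p$. The infinite group $E\cap(1+p\OO)$ lies in the second factor. Its closure has some finite index $p^e$ there, and $\psi$ is trivial on it. So for $m>e+1$, the restriction of $\psi$ to $1+p\OO$ is $Q^{\Tr(\log z)/p}$ times a character of order dividing $p^e$, where $Q$ is a primitive $p^{m-1}$-th root of unity.

Put $T=Q-1$, so that $\val_p(T)=1/(p^{m-2}(p-1))$. Then $\lambda\equiv\lambda_{\eps,T}$ modulo $\zeta-1$, where $\zeta$ has order $p^{e+1}$. For $m$ large, independently of $\lambda$, Theorem \ref{thm:const} gives the first equality.

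Now fix $m$. Let $\Phi(\eps)=\sum Y^s$, summed over $s\in\val_p(T)\Sigma_\eps$. Let $R_i$ be the operator on functions of $\eps$ given by $(R_i\Phi)(\eps)=Y\Phi(\eps\bar\rho_i)$. All the weights in Proposition \ref{prop:bgg} are arithmetic of conductor $p^m$. So the generating function of $\SS(\lambda)$ is
\begin{equation}\label{eq:gen}
(1-R_1^{n_1+1})(1-R_2^{n_2+1})\Phi(\eps).
\end{equation}
In parallel weight $2$ this is $\Phi_2:=(1-R_1)(1-R_2)\Phi$. Hence $\Phi=\sum_{a,b\ge0}R_1^aR_2^b\Phi_2$, and \eqref{eq:gen} is the part of this sum with $a\le n_1$ and $b\le n_2$.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

In this section and the next, $B=\FF[[T]]$. We use the following bound, which is proved in Section \ref{sec:gap}.

\begin{prop}\label{prop:gap}
There is a constant $C$ such that $\gap(s)\le C(s+1)$ for all $s\ge0$.
\end{prop}

The other ingredient is a supply of operators which nearly commute with $A$. Identify the polynomial ring in two variables over $\FF$ with $\mathrm{Sym}(\OO\otimes\FF)$, using the basis $\omega_1,\omega_2$. The group $(\OO/p)^\times$ acts on $\OO\otimes\FF$ with a basis of two eigenvectors. Let $\vartheta_1,\vartheta_2$ be their $(p^2-1)$-th powers. These are invariant and algebraically independent.

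\begin{prop}\label{prop:sym}
Let $\vartheta$ be a monomial in $\vartheta_1,\vartheta_2$ and let $P$ be a power of $p$. Let $\Theta$ be the common matrix of $\vartheta(z)^P$ on $S(L)=L^t$ and of $\vartheta(z^+)^P$ on $S(L^+)=(L^+)^t$. Then $\Theta A\equiv A\Theta\bmod T^P$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:mahler}(3), each term \eqref{eq:term} is a constant times the composite of three maps: $f\mapsto f|\iota_a$ from $L$ to $M$, the map $B_\gamma g=Q^G\cdot(g\circ\gamma)$ on $M$, and $g\mapsto\ee_cg$ from $M$ to $L^+$. We show that each map intertwines the relevant operators $\vartheta(z)^P$, $\vartheta(\delta)^P$, $\vartheta(z^+)^P$ modulo $T^P$. We use repeatedly that commuting operators which agree modulo $T$ have $P$-th powers which agree modulo $T^P$.

On $L$, the operator $z_\alpha$ is $T^{-5}\Delta_\alpha^p$ plus $T$ times a polynomial in $\Delta_\alpha$, and $(T^{-5}\Delta_\alpha^pf)|\iota_a=\delta_\alpha(f|\iota_a)$. This deals with the first map. For the third, use \eqref{eq:zplus}, together with $\beta\equiv-1\bmod T$ and $\vartheta(-\delta)=\vartheta(\delta)$.

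For the second map, let $w\in\OO$ and write $[w]$ for translation by $w$. We have $G(x+Pw)=G(x)+PG'(x)$ with $G'$ small, and $Q^{PG'}\in1+T^{10P}M$. By \eqref{eq:gamma},
\[\gamma(x+Pw)=\gamma(x)+Puw+pPH(x),\]
where the coordinates of $H$ are as in Lemma \ref{lem:mahler}(2). In particular $e_n\circ H\in T^{-5|n|}M$. For $g\in M$, Mahler's expansion gives
\[g(\gamma(x+Pw))=\sum_{n\in\ZZ_{\ge0}^2}e_n(H(x))\,(\Delta^{pPn}g)(\gamma(x)+Puw).\]
The terms with $n\ne0$ lie in $T^{5(pP-1)}M\subset T^{6P}M$. Hence
\[([w]-1)^PB_\gamma\equiv B_\gamma([uw]-1)^P\bmod T^{6P}\]
on $M$. Now $T^{-5}([w]-1)\equiv\delta(w):=w_1\delta_1+w_2\delta_2\bmod T$, so $\delta(w)^PB_\gamma\equiv B_\gamma\delta(uw)^P\bmod T^P$. The operator $\vartheta(\delta)^P$ is a polynomial in the $\delta(w)^P$, and $\vartheta$ is invariant under $u$. So it commutes with $B_\gamma$ modulo $T^P$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
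For an integer $N\ge1$, let $d_s(N)$ be the largest number of finitely supported integral row vectors $\xi$, with linearly independent reductions, such that $\xi H_s\equiv0\bmod T^N$. If $n\ge s+N$, then
\[H_s\equiv\begin{pmatrix}H_s(n)&*\\0&1\end{pmatrix}\bmod T^N,\]
and the rows of $*$ are finitely supported modulo $T^N$. So $d_s(N)$ is the number of elementary divisors of $H_s(n)$ which are at least $N$. By \eqref{eq:gap},
\begin{equation}\label{eq:sum}
\sum_{N\ge1}d_s(N)\le\gap(s).
\end{equation}

Suppose that $d_s(p^r)>0$ for some $s$ and $r$, and let $\xi$ be a corresponding vector. Let $n$ be a positive multiple of $p^r$, and put $s'=s+(p-1)(p^2-1)n$. Take $P\in\{p,\dots,p^r\}$, and let $\Theta$ be the matrix attached by Proposition \ref{prop:sym} to $P$ and $\vartheta_1^a\vartheta_2^b$, where $a+b=n/P$.

A non-zero entry of $\Theta$ in position $(j,j')$ has $h(j')-h(j)=s'-s$. Proposition \ref{prop:sym} therefore gives $\Theta H_{s'}\equiv H_s\Theta\bmod T^P$, and so $(\xi\Theta)H_{s'}\equiv0\bmod T^P$.

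Finitely supported row vectors over the residue field form a free module over the polynomial ring in the two shifts. Hence the $n/P+1$ vectors $\xi\Theta$ have independent reductions, and $d_{s'}(P)\ge n/P$. As $d_{s'}$ is non-increasing, \eqref{eq:sum} and Proposition \ref{prop:gap} give
\[C(s'+1)\ \ge\ \sum_{l=1}^r(p^l-p^{l-1})\,d_{s'}(p^l)\ \ge\ r\Big(1-\frac1p\Big)n .\]
Letting $n\to\infty$, we find $r\le Cp(p^2-1)$. So we may take $N_0=p^r$ for any larger $r$.
\end{proof}

\begin{rmrk}\label{rmrk:deg}
In degree $g$ one would obtain about $(n/P)^{g-1}$ vectors, to be compared with a gap of order $n^{g-1}$. The relevant series is then $\sum_PP^{2-g}$. It diverges for $g=2$ and converges for $g\ge3$, so a further idea is needed in higher degree.
\end{rmrk}

\section{Proof of Proposition \ref{prop:gap}}\label{sec:gap}

We first prove a local statement which says that $U_p$ cannot nearly exchange the indices where $h$ is small with those where it is large. We then show that, after localizing at a system of Hecke eigenvalues, long intervals of values of $h$ are missing. Together these determine a coefficient of the characteristic power series up to an error $O(s)$.

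\begin{nota}
\begin{enumerate}
\item Let $\AH(z)=\exp(\sum_{n\ge0}z^{p^n}/p^n)$ be the Artin--Hasse series. Define $\pi$ by $\AH(\pi)=1+T$, so that $\FF[[\pi]]=\FF[[T]]$.
\item A function on $\OO/p$ has \emph{degree at most $r$} if it is a combination of the $e_i$ with $i\in\{0,\dots,p-1\}^2$ and $|i|\le r$. One may equally use the monomials $\tau_1^{i_1}\tau_2^{i_2}$ with the same $i$. For the pairing given by summation over $\OO/p$, a function orthogonal to all functions of degree at most $r$ has degree at most $2p-3-r$.
\item Let $J\subset I$ be the group of matrices which are diagonal modulo $p$.
\end{enumerate}
\end{nota}

In the next two statements $z,z_1,z_2$ are variables. Regard $\FF((z))$ as a $p$-dimensional space over $\FF((\pi))$ by setting $\pi=z^p$. For integers $n,n'$ and $0\le a\le p-1$, consider the subspaces
\[V_a=z^n\langle1,z^{-1},\dots,z^{-a}\rangle,\qquad V'_a=\AH(z)\,z^{n'}\langle1,z^{-1},\dots,z^{-a}\rangle .\]

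\begin{lem}\label{lem:flags}
For $0\le a\le p-2$ we have $\FF((z))=V_a\oplus V'_{p-2-a}$. The projection to $V_a$ lowers $\ord_z$ by at most $p-1$.
\end{lem}

\begin{proof}
It suffices to show that $f'/f\notin1+z^p\FF[[z]]$ for non-zero $f\in V_a$ and $f'\in V'_{p-2-a}$. Write $f=z^lR$ and $f'=\AH(z)z^{l'}R'$, where $R,R'$ are primitive polynomials over $\FF[[\pi]]$ of degrees at most $a$ and $p-2-a$.

The derivation $\theta=z\,d/dz$ kills $\pi$, and $\theta\AH/\AH=z+\pi+\pi^p+\cdots$. So
\[RR'\,\frac{\theta(f'/f)}{f'/f}=(z+c)RR'+R\,\theta R'-R'\,\theta R\]
for some $c\in\FF[[\pi]]$. Modulo $\pi$, the right side is a polynomial of degree exactly $\deg\bar R+\deg\bar R'+1\le p-1$. It is therefore not divisible by $z^p$. It would be divisible by $z^p$ if $f'/f\in1+z^p\FF[[z]]$.
\end{proof}

\begin{prop}\label{prop:local}
Let $\chi$ be an $\FF$-valued character of $(\OO/p)^\times$. Let $\phi:\SL_2(\OO)\to\FF[T]/T^4$ satisfy
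\[\phi(gu)=\chi(u_{22})\,Q^{\Tr(\log u_{22})/p}\,\phi(g)\qquad(u\in J\cap\SL_2(\OO)).\]
Suppose that for every $g$, the functions $b\mapsto\phi(g\,n(b))$ and $b\mapsto\phi(g\,n^-(b))$ on $\OO/p$ have degrees at most $r$ and $r'$, where $r+r'\le2p-7$. Then $\phi\equiv0\bmod T$.
\end{prop}

\begin{proof}
If $r<0$ or $r'<0$ then $\phi=0$, so assume $r,r'\ge0$.

\emph{Step 1: coordinates on $\FF[[\OO]]$.} These are Cartier's coordinates. Define the permutation $\sigma$ of $\{1,2\}$ by $\tau_{\sigma(\alpha)}\equiv\tau_\alpha^p\bmod p$. For $x\in\OO$ put
\[\mathbf a(x)=\exp\Big(\sum_{\alpha=1}^2\tau_\alpha(x)\sum_{n\ge0}Y_{\sigma^n(\alpha)}^{p^n}/p^n\Big).\]
This is a homomorphism in $x$. For Teichm\"uller $x$ it equals $\prod_\alpha\AH(\tau_\alpha(x)Y_\alpha)$. Such $x$ generate a dense subgroup, so $\mathbf a(x)\in W[[Y_1,Y_2]]$ for all $x$. Looking at linear terms, its reduction gives an isomorphism $\FF[[\OO]]\cong\FF[[Y_1,Y_2]]$ with $[x]\mapsto\mathbf a(x)$.

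We need two substitutions. The map $Y_{\sigma(\alpha)}\mapsto Y_\alpha^p$ sends $[x]$ to $[px]$, as one checks for Teichm\"uller $x$. For Teichm\"uller $b$, the map $Y_\alpha\mapsto\tau_\alpha(b)\pi$ sends $[x]$ to $Q^{\Tr(bx)}$, directly from the definition.

\emph{Step 2: an identity of power series.} Let $w=\smat0{-1}10$. For Teichm\"uller $b$ and $y\in\OO$, put
\[F_b(y)=\phi(n(y)\,w\,n(b)),\qquad F'_b(y)=\phi(n(y)\,n^-(b)).\]
Moving $n(px)$ to the right past $w\,n(b)$ or $n^-(b)$ gives an element of $J$ with lower right entry $1-pbx$. So translation by $px$ multiplies $F_b$ and $F_b'$ by $Q^{-\Tr(bx)}$.

Let $\FF[[\OO]]$ act by translation. By Step 1, $Y_\alpha^p$ acts on these functions as $-\tau_\alpha(b)^p\pi$. When $b$ is a unit, setting $z_\alpha=-Y_\alpha/\tau_\alpha(b)$ gives an action of
\[\mathcal R=\FF[[\pi]][z_1,z_2]/(z_1^p-\pi,\ z_2^p-\pi).\]
The identity $w\,n(b)=n(-1/b)\,n^-(b)\diag(1/b,b)$ then gives
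\[F_b=\chi(b)\,[-1/b]\,F'_b=\chi(b)\AH(z_1)\AH(z_2)\,F'_b .\]

The ring $\mathcal R$ has the basis $z^\mu$, $\mu\in\{0,\dots,p-1\}^2$, over $\FF[[\pi]]$. Let $\res$ be the coefficient of $(z_1z_2)^{p-1}$. For the pairing $\res(ff')$, the element dual to $z^\mu$ is $z^{\mu^*}$, where $\mu^*=(p-1,p-1)-\mu$. Define $R_b\in\mathcal R/\pi^4$ by $\res(R_bf)=(fF_b)(0)$ for all $f\in\mathcal R$, and define $R'_b$ likewise. Then
\[R_b=\chi(b)\AH(z_1)\AH(z_2)R'_b .\]
Expand in characters of $b\in(\OO/p)^\times$, a group of order prime to $p$. Let $R$ be the coefficient of a character $\chi_0$ in $R_b$, and let $R'$ be the coefficient of $\chi_0/\chi$ in $R'_b$. We get
\begin{equation}\label{eq:pade}
R\equiv\AH(z_1)\AH(z_2)\,R'\bmod\pi^4 .
\end{equation}

\emph{Step 3: the degree conditions.} The coefficient of $z^\mu$ in $R_b$ is $\pm\tau_1(b)^{\mu_1}\tau_2(b)^{\mu_2}(Y^{\mu^*}F_b)(0)$. The last factor is a fixed linear combination of values $F_b(y)$, so it has degree at most $r$ in $b$. Hence $z^\mu$ occurs in $R$ only if
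\[\chi_0=\tau_1^{\mu_1+i_1}\tau_2^{\mu_2+i_2}\quad\text{for some }i\in\{0,\dots,p-1\}^2\text{ with }|i|\le r .\]

Write $\chi_0=\tau_1^{n_1}\tau_2^{n_2}$ as follows. If $p$ is inert, $n_1,n_2$ are the base $p$ digits of an exponent in $[0,p^2-2]$. If $p$ is split, $0\le n_\alpha\le p-2$. Let $a_\alpha$ be the least non-negative residue of $n_\alpha-\mu_\alpha$ modulo $p$. We claim that $a_\alpha\le i_\alpha+1$. In the inert case, addition of digits with cyclic carrying gives $n_\alpha-\mu_\alpha\equiv i_\alpha$ or $i_\alpha+1\bmod p$. In the split case the same holds, except when $\mu_\alpha=i_\alpha=p-1$, where the claim is trivial.

So $a_1+a_2\le r+2$. Lift $R$ and $R'$ to $\mathcal R$ using the same monomials. Identify $\mathcal R[1/\pi]$ with $\FF((z_1))\otimes_{\FF((\pi))}\FF((z_2))$. In each factor take the flags of Lemma \ref{lem:flags}, with $n,n'$ coming from $\chi_0$ and $\chi_0/\chi$. Then
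\[R\in\sum_{a_1+a_2\le r+2}V_{a_1}\otimes V_{a_2},\qquad\AH(z_1)\AH(z_2)R'\in\sum_{a_1+a_2\le r'+2}V'_{a_1}\otimes V'_{a_2}.\]

\emph{Step 4: projection.} By Lemma \ref{lem:flags}, each factor is the direct sum of the lines $\ell_a=V_a\cap V'_{p-1-a}$. The projection to a line is a difference of two of the projections in that lemma (or the identity, or zero), so it lowers valuations by at most $(p-1)/p$. Here $v(z_\alpha)=1/p$, and the $z^\mu$ form an orthogonal basis.

Let $\Pi$ be the projection to $\bigoplus_{a_1+a_2\le r+2}\ell_{a_1}\otimes\ell_{a_2}$. It fixes $R$. The element $\AH(z_1)\AH(z_2)R'$ involves only lines with $a_1+a_2\ge2p-4-r'>r+2$, so $\Pi$ kills it. Applying $\Pi$ to \eqref{eq:pade} gives $v(R)\ge4-2(p-1)/p$. So each coefficient of $R$ has valuation at least $4-4(p-1)/p>0$.

This holds for all $\chi_0$. Hence $\phi(w\,n(1))=\res(R_1)\equiv0\bmod T$. The hypotheses are invariant under left translation of $\phi$, so $\phi\equiv0\bmod T$.
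\end{proof}

\begin{prop}\label{prop:global}
Let $a\ge0$ be an integer, and let $f\in S(L)$ satisfy $T^af\in S(L^+)$.
\begin{enumerate}
\item If $U_pf\in T^4S(L^+)+T^{a+11}S(L)$, then $f\in TS(L)$.
\item If $U_pf\in TS(L^+)+T^{a+11}S(L)$, then $f\bmod T$ lies in a subspace of $S(L)/T$ which depends only on $a$ and has dimension at most $2tp^2(a+1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal H_\ell$ be the $\FF$-span of the $e_k$ with $|k|\le\ell$, modulo those with $|k|<\ell$. The group $(\OO/p)^\times$ acts on it by dilation, and it is a direct sum of characters. For $g\in M$ put
\[[g]_\ell=\sum_{|k|=\ell}\delta^kg(0)\,e_k\in\mathcal H_\ell\otimes\FF[T]/T^4 .\]
Let $\gamma\in I$ with $p^2\mid\gamma_{21}$. By Lemma \ref{lem:mahler}, $[g|\gamma]_\ell$ is $\nu(\det\gamma)\kappa(\gamma_{22})$ times the dilation of $[g]_\ell$ by $\gamma_{11}/\gamma_{22}$.

Put $\phi_\ell(x)=[f(x)|\iota_0]_\ell$ for $x\in D_f^\times$, and write $\phi_\ell(x)_k$ for its coefficients. If $u\in J$, then $\iota_0^{-1}u\iota_0$ is such a $\gamma$. So for each $x$, the components of $g\mapsto\phi_\ell(xg)$ in an eigenbasis of $\mathcal H_\ell$ satisfy the transformation law of Proposition \ref{prop:local}.

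Let $j=i+pk$ have level $\ell$. By Lemma \ref{lem:lattices}(1), the $j$-th coordinate of $f(x)$ in $L$ is, modulo $T^4$, the $i$-th Mahler coefficient of $b\mapsto\phi_\ell(x\,n(b))_k$. By hypothesis it is divisible by $T^{h(j)-a}$. So this function of $b$ has degree at most
\[r=a-(p-1)\ell+3 .\]

Next, $(U_pf)(x\iota_0)=\sum_{c\in\mathcal C}\big(f(x\,n^-(-c))|\iota_0\big)|n^-(pc)$. By Lemmas \ref{lem:mahler} and \ref{lem:lattices}(2), its $j$-th coordinate in $L^+$ is $\beta^\ell\mu(y^i)$ modulo $T^4$, where
\[\mu(\varphi)=\sum_{c\in\mathcal C}\varphi(c)\,\phi_\ell(x\,n^-(-c))_k\in\FF[T]/T^4 .\]
Put $a'=a+11-(p-1)\ell$. In case (1), $\mu(y^i)$ is divisible by $T^{a'-|i|}$ for $i\in\{0,\dots,p-1\}^2$. The same then holds for all $i\in\ZZ_{\ge0}^2$, because $y_\alpha$ satisfies a monic equation of degree $p$ over $B$.

Modulo $T^4$ we have $c_\alpha=\log(1+Ty_\alpha)/\log(1+T)$, with the logarithms truncated after degree $4$. In this expression the coefficient of $y_\alpha^{1+l}$ is divisible by $T^l$. Hence $\mu(c_1^{i_1}c_2^{i_2})$ is divisible by $T^{a'-|i|}$, and it vanishes for $|i|\le a'-4$. So $c\mapsto\phi_\ell(x\,n^-(c))$ has degree at most
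\[r'=2p+1-a' .\]
Since $r+r'=2p-7$, Proposition \ref{prop:local} gives $\phi_\ell\equiv0\bmod T$ for every $\ell$. This proves (1).

In case (2), suppose first that $(p-1)(\ell+2)\le a$. Then $h(j)\le a$ for all $j$ of level $\ell$. So every $\mu(y^i)$ vanishes modulo $T$, and $\phi_\ell\equiv0\bmod T$. If instead $(p-1)\ell>a$, the coordinates of $f$ of level $\ell$ vanish modulo $T$ because $T^af\in S(L^+)$. At most two levels remain, and each has $tp^2(\ell+1)$ indices.
\end{proof}

We now use the Hecke operators at the places outside a finite set containing $p$, the level and the discriminant of $D$. The compact module $L$ is an inverse limit of finite $\FF[I/E]$-modules, whose constituents are characters $\chi$ of $I/E$. The functor $S$ is exact. So
\[S(L)=\bigoplus_\mm S(L)_\mm,\]
where $\mm$ runs over the finitely many maximal ideals of the Hecke algebra occurring in some $S(\chi)$. The same holds for $S(L^+)$, compatibly with $U_p$ and with the inclusion.

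Filter $S(L)_\mm/T$ by the images of $S(L)_\mm\cap T^{-h}S(L^+)_\mm$ for $h\ge0$. The jumps, counted with multiplicity, are the \emph{Hodge numbers} of $\mm$. Their union over $\mm$ is the multiset of the $h(j)$.

\begin{lem}\label{lem:missing}
For every $\mm$ and every $s\ge0$, there is an integer $a\in[s,s+p]$ such that $\mm$ has no Hodge number strictly between $a$ and $a+11$.
\end{lem}

\begin{proof}
For a character $\chi$ of $I$, define $e(\chi)\in\ZZ/(p-1)$ by $\chi(\diag(1,\zeta))=\zeta^{e(\chi)}$ for $\zeta\in\mu_{p-1}(\ZZ_p)$. We claim that the $e(\chi)$ with $S(\chi)_\mm\ne0$ lie in four intervals of $11$ residues each.

Such an eigensystem lifts to a form of parallel weight $2$ on which $I$ acts by the Teichm\"uller lift of $\chi$. The semisimplified reduction $\bar\rho$ of its Galois representation depends only on $\mm$. At a prime $\mathfrak p\mid p$, some Jordan--H\"older factor
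\[\bigotimes_{\tau}\ \det{}^{a_\tau}\otimes\mathrm{Sym}^{b_\tau-1},\qquad0\le a_\tau\le p-1,\quad1\le b_\tau\le p,\]
of the principal series of $\mathrm{GL}_2(\OO_F/\mathfrak p)$ induced from $\chi$ is a weight, in the sense of \cite{BDJ}, of the semisimplification of $\bar\rho$ at $\mathfrak p$. Indeed, if the form is a principal series at $\mathfrak p$, its Galois representation is potentially Barsotti--Tate of type $\chi$ \cite{Ski}. By \cite[Theorem A]{GK}, its reduction has a crystalline lift whose Hodge type is a Jordan--H\"older factor of this type. By the main local theorem of \cite{GLS}, that factor is a weight in the sense of \cite{BDJ}. Otherwise the form is Steinberg or one-dimensional at $\mathfrak p$. Then $\chi=\chi_1\circ\det$ there, the semisimplification on inertia is $\chi_1$ times the sum of the trivial and cyclotomic characters, and $\chi_1\circ\det$ is a weight. The choice of normalization does not affect the count below.

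The recipe of \cite[Section 3]{BDJ} writes the inertial characters of $\bar\rho$ as products of fundamental characters with exponents $y_l\in[0,2p-1]$. The two exponents belonging to $\tau$ are $a_\tau$ and $a_\tau+b_\tau$. Let $x_l\in[0,p-1]$ be the digits of the same characters. Then $y_l+\gamma_{l-1}=x_l+p\gamma_l$ for cyclically indexed integers $\gamma_l$. Considering the largest and smallest $\gamma_l$ shows that they either lie in $\{0,1,2\}$ or all equal $-1$. So modulo $p-1$, each of $a_\tau$ and $a_\tau+b_\tau$ is within $2$ of one of two residues which depend only on $\bar\rho$ and $\tau$.

By the list of Jordan--H\"older factors in \cite[Proposition 1.1]{Dia}, we have $e(\chi)\equiv e_{\tau_1}+e_{\tau_2}$ with $e_\tau\in\{a_\tau,a_\tau+b_\tau-1\}$. So $e(\chi)$ lies in one of four translates of $[-6,4]$. This proves the claim. Since $p-1\ge100=4\cdot11+4\cdot14$, some $14$ consecutive residues are omitted.

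The $h$-th graded piece of $L/T$ is spanned by the basis vectors with $h(j)=h$. By the description of coordinates in the proof of Proposition \ref{prop:global}, $\diag(1,\zeta)$ acts on the class of the $j$-th vector by $\bar\kappa\bar\nu(\zeta)\zeta^{-|i|-|k|}=\bar\kappa\bar\nu(\zeta)\zeta^{-|j|}$. So there is a residue class of $n$ modulo $p-1$ such that each Hodge number of $\mm$ equals $h(j)$ for some $j$ with $|j|\notin[n+1,n+14]$.

Now $h(j)-(|j|-\lfloor|j|/p\rfloor)\in\{0,1\}$. Put $a=n-\lfloor n/p\rfloor+1$. Then $|j|\le n$ gives $h(j)\le a$, and $|j|\ge n+15$ gives $h(j)\ge a+13$. As $n\ge0$ runs through its class, $a$ starts below $p$ and increases in steps smaller than $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Fix $s$ and $\mm$, and choose $a$ as in Lemma \ref{lem:missing}. Let $h_1,\dots,h_n$ be the Hodge numbers of $\mm$ which are at most $a$. Apply the Smith normal form to the finite image of $S(L^+)_\mm$ in $S(L)_\mm/T^{a+11}$. This gives decompositions
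\[S(L)_\mm=\bigoplus_{l=1}^nBf_l\oplus S',\qquad S(L^+)_\mm=\bigoplus_{l=1}^nBT^{h_l}f_l\oplus S'',\qquad S''\subset T^{a+11}S',\]
with $S'$ closed. Accordingly
\[U_p=\begin{pmatrix}\Lambda A_{11}&\Lambda A_{12}\\T^{a+11}A_{21}&T^{a+11}A_{22}\end{pmatrix},\qquad\Lambda=\diag(T^{h_l}),\]
where the four operators $A_{**}$ are integral.

By Proposition \ref{prop:global}(1), every elementary divisor of $A_{11}$ is at most $3$. By Proposition \ref{prop:global}(2), at most $2tp^2(a+1)$ of them are non-zero. So $T^3A_{11}^{-1}$ is integral and
\[v(\det A_{11})\le6tp^2(a+1).\]

Use the Gauss valuation with $v(X)=-(a+5)$. The matrix $(X\Lambda A_{11})^{-1}$ is divisible by $T^2$. So $\det(1-X\Lambda A_{11})$ is $\det(-X\Lambda A_{11})$ times an element congruent to $1$. Also $(1-X\Lambda A_{11})^{-1}X\Lambda A_{12}$ has valuation at least $-3$, while $v(XT^{a+11})=6$. Hence the Schur complement of the upper left block of $1-XU_p$ is congruent to $1$ modulo $T^3$. It follows that the coefficient of $X^n$ in $\det(1-XU_p\mid S(L)_\mm)$ has valuation $\sum_lh_l+v(\det A_{11})$.

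Therefore, for the Gauss valuation with $v(X)=-s$, this determinant has valuation at most
\[\sum_{l=1}^n(h_l-s)+6tp^2(s+p+1).\]
The $h_l$ include all Hodge numbers of $\mm$ up to $s$, and none exceeds $s+p$. Gauss valuations are additive in products. Summing over $\mm$, we obtain
\[\gap(s)\le\sum_{s<h(j)\le s+p}(h(j)-s)+6tp^2(s+p+1)\cdot\#\{\mm\}.\]
The number of $j$ with $h(j)=h$ is $O(h+1)$, so the right side is $O(s+1)$.
\end{proof}

\section{Scaling of slopes}

We end with three consequences. The first computes the classical slopes for each conductor from those for the previous one.

\begin{cor}\label{cor:rec}
Let $m\ge m_0$. Let $\lambda$ and $\lambda'$ be arithmetic weights of parallel weight $2$, with the same reduction and with conductors $p^m$ and $p^{m+1}$. Then
\[\SS(\lambda')=\bigcup_{a=0}^{p-1}\bigcup_{b=0}^{p-1}\frac1p\big(\SS(\lambda_{a,b})+a+b\big).\]
\end{cor}

\begin{proof}
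We use the notation of the proof of Theorem \ref{thm:main} for conductor $p^m$. By that theorem, overconvergent slopes of conductor $p^{m+1}$, multiplied by $p$, have generating function $\Phi$. Also $\{\bar\rho_1^{\,p},\bar\rho_2^{\,p}\}=\{\bar\rho_1,\bar\rho_2\}$. So by Proposition \ref{prop:bgg}, the generating function of $p\,\SS(\lambda')$ is
\[(1-R_1^p)(1-R_2^p)\Phi=\sum_{0\le a,b<p}R_1^aR_2^b\Phi_2 .\qedhere\]
\end{proof}

\begin{cor}
Put $d=p^{m_0-2}(p-1)(p^2-1)$. Each $\Sigma_\eps$ is a finite union of multisets of the form
\[\{\beta+d(a+b):a,b\ge0\},\qquad\beta\in\QQ_{\ge0}.\]
In particular its elements have bounded denominators. The finitely many classical slopes in parallel weight $2$ and conductor $p^{m_0}$ determine the slopes in all arithmetic weights of conductor at least $p^{m_0}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} with $m=m_0$, and group the pairs $(a,b)$ by their classes modulo $p^2-1$.
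\end{proof}

The weights $\lambda_{\eps,T}$ with $|T|<1$ form a disc of parallel weights, as in the eigencurve of Kisin--Lai \cite{KL}, up to a tame twist. Over this disc we obtain the picture known over $\QQ$ from \cite{BK,LWX}.

\begin{cor}
Let $N$ be as in Theorem \ref{thm:const}. Over the annulus $0<\val_p(T)<1/N$, the spectral curve of $U_p$ in the weights $\lambda_{\eps,T}$ is a disjoint union of spaces $\mathcal Z_\sigma$, one for each distinct $\sigma\in\Sigma_\eps$. Each $\mathcal Z_\sigma$ is finite and flat over the annulus, of degree the multiplicity of $\sigma$. The slope at each of its points is $\sigma\val_p(T)$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:const}, the Newton polygon at every point of the annulus is $\val_p(T)$ times a fixed polygon. Weierstrass factorization at its vertices, over each affinoid subannulus, gives the pieces. They glue by uniqueness of the factorization.
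\end{proof}

\begin{rmrk}
The example of \cite{Bi3} lies outside our hypotheses, but it is consistent with Corollary \ref{cor:rec}. In conductor $8$, take the weight two slopes $\{1,1\}$ listed in \cite[Section 5]{Bi3}, and suppose that each of the two other relevant components has the single slope $1$. Two steps of the recursion give the slopes $\frac14,\frac12,\frac34,1,\frac54,\frac32,\frac74$ with multiplicities $2,2,4,6,4,2,2$. These are the values computed there in conductor $32$. The size of $p$ matters in our proof chiefly through Lemma \ref{lem:missing}, so small primes would require a different proof of Proposition \ref{prop:gap}.
\end{rmrk}

\end{document}
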